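\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\OPT}{\mathtt{OPT}}
\newcommand{\mst}{\mathsf{mst}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}

\title{Approximating the Held--Karp Bound for Metric TSP in\\ $\tO(m+n/\eps)$ Work and $\tO(1/\eps)$ Depth}
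\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that approximates the Held--Karp bound of an undirected graph with $n$ nodes and $m$ edges within a factor of $1+\eps$, in $\tO(m+n/\eps)$ work and $\tO(1/\eps)$ depth.\footnote{The notation $\tO(\cdot)$ suppresses factors polylogarithmic in $m$ and $1/\eps$.} The parallel algorithm of Koh, Weinstein and Yingchareonthawornchai uses $\tO(m/\eps^4)$ work and $\tO(1/\eps^4)$ depth, and the sequential algorithm of Chekuri and Quanrud uses $\tO(m/\eps^2)$ time. In our bound, the accuracy does not multiply the number of edges. The work is therefore nearly linear for every $\eps\ge n/m$.

There are two ingredients. The first is a multiplicative weights method with \emph{friction}, for LPs whose columns are differences of a small number of sparse vectors. It runs for $\tO(1/\eps)$ rounds, but examines an average column only polylogarithmically many times. The second is a system of \emph{hubs} for near-minimum cuts, which reduces the Held--Karp bound to polylogarithmically many such LPs.
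\end{abstract}

\tableofcontents

\section{Introduction}

An instance of Metric TSP is a connected undirected graph $G=(V,E)$ with $n$ nodes, $m$ edges and costs $c\in\R^E_{>0}$. The task is to find a cheapest closed walk through all the nodes. The standard lower bound on its cost is the \emph{Held--Karp bound}~\cite{HK70}, the value of the Subtour Elimination LP on the shortest-path metric of $(G,c)$.

\paragraph{The Cut Covering LP.}
Cunningham (see~\cite{MMP90}) and Goemans and Bertsimas~\cite{GB93} proved that the Held--Karp bound equals $2\,\OPT$, where
\begin{equation}\label{lp:cc}
\OPT:=\min\big\{c^\top x:\ x\in\R^E_{\ge0},\ \ x(\delta(S))\ge1\ \text{ for all }\emptyset\ne S\subsetneq V\big\}.
\end{equation}

\paragraph{Fast Algorithms for the Cut Covering LP.}
Plotkin, Shmoys and Tardos~\cite{PST95} approximated \eqref{lp:cc} by multiplicative weights updates (MWU). Chekuri and Quanrud~\cite{CQ17} brought the running time of this approach down to $\tO(m/\eps^2)$. Koh, Weinstein and Yingchareonthawornchai~\cite{KWY24} gave the first parallel algorithm with nearly linear work and polylogarithmic depth for fixed $\eps$. It takes $\tO(m/\eps^4)$ work and $\tO(1/\eps^4)$ depth. We improve both bounds, and the sequential running time as well.

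\begin{theorem}[Main]\label{thm:main}
There is a randomized parallel algorithm that, given $(G,c)$ and $0<\eps<1/2$, outputs with high probability a feasible solution to \eqref{lp:cc} of cost at most $(1+\eps)\OPT$, and hence a $(1+\eps)$-approximation to the Held--Karp bound. It takes $\tO(m+n/\eps)$ work and $\tO(1/\eps)$ depth.
\end{theorem}

For $\eps\ge n/m$, the work matches the input size up to polylogarithmic factors. For example, the Held--Karp bound of an explicitly given $n$-point metric can be approximated within $1+1/n$ in $\tO(n^2)$ work. The bounds of~\cite{CQ17} and~\cite{KWY24} for this task are $\tO(n^4)$ and $\tO(n^6)$. We do not prove that the term $n/\eps$ is necessary, and we have not optimized the polylogarithmic factors, which are large.

\subsection{First-Order Methods for Packing/Covering LPs}

For explicit LPs, $\tO(1/\eps)$ parallel iterations are known to suffice in two settings. Sherman's area convexity~\cite{She17,JT23} achieves this for games between a box and a simplex. Diakonikolas and Kornowski~\cite{DK26} recently achieved it for packing and covering LPs with multiplicative error. They also proved that deterministic algorithms which access the matrix only through matrix-vector products cannot do substantially better.

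Each iteration of these methods reads the whole matrix. Even if the exponentially many constraints of \eqref{lp:cc} could be handled for free, they would spend $m/\eps$ work on the edges. To prove Theorem~\ref{thm:main}, we must leave almost all edges unread in a typical iteration, and still notice promptly when one of them becomes important.

\subsection{Our Approach}

\paragraph{Difference Programs.}
We first isolate a class of LPs for which this is possible.

\begin{definition}
A \emph{difference program} consists of a simple digraph with $N$ nodes and $M$ arcs, a vector $a_i\in\R^d$ with $\tO(1)$ nonzero entries for each node $i$, and vectors $b\in[-1,1]^M$ and $h\in\R^d$, where $d=\tO(N)$ and $\|h\|_1\le1$. Its matrix $A$ has a row $A_e=a_i-a_j$ for each arc $e=(i,j)$, and we require $\|A_e\|_1\le1$. The \emph{value} of $y\in\R^M_{\ge0}$ is
\[\val(y):=b^\top y+\|h-A^\top y\|_1.\]
\end{definition}

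Here, simple means that there are no loops and that no two arcs have the same pair of endpoints.

\begin{theorem}[MWU with Friction]\label{thm:solver}
Given a difference program and $N^{-O(1)}\le\eps<1$, one can compute with high probability a vector $y\ge0$ such that $\val(y)\le\val(y^*)+\eps$ for all $y^*\ge0$ with $\|y^*\|_1\le1$. This takes $\tO(M+N/\eps)$ work and $\tO(1/\eps)$ depth.
\end{theorem}

In MWU, every dual constraint has a weight that depends on its cumulative violation. We update a weight only when this violation has moved noticeably, and we detect such movements with expanders. The difficulty is that the violations may oscillate. We therefore add a small \emph{friction} term to the weights, which is positive after an upward movement and negative after a downward one. In the regret analysis, this term earns an amount proportional to the movement. Hence, either there are few updates, or the earnings are so large that the average iterate is already good enough and we can stop.

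\paragraph{Hubs for the Cut Covering LP.}
A feasible solution $x$ can be improved by mixing it with a cheap vector that covers its near-minimum cuts. We show that every edge $\{u,v\}$ has a \emph{hub}, a node that belongs to every near-minimum set containing $u$ and $v$, and that each node needs only $\tO(1)$ distinct hubs. The effect of an edge on the near-minimum cuts can then be written as a term that depends on $v$, minus a term that depends on $u$ and the hub. This gives a difference program with $\tO(n)$ nodes and $2m+\tO(n)$ arcs.

\subsection{Related Work}

Detecting large slack changes by expander decompositions, together with a dyadic schedule of lazy updates, is due to van den Brand et al.~\cite{BLN20}. A parallel version appears in~\cite{BGJV25}. In those works, the number of changes is bounded through the short steps of an interior point method. Friction plays this role for us. Our friction term is the classical stop operator of hysteresis theory~\cite{KP89}. Dry friction was used by Adly and Attouch~\cite{AA20} for a different purpose in optimization, namely finite convergence.

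Like~\cite{CQ17,KWY24}, we access near-minimum cuts through Karger's tree packing~\cite{Kar00}. Our pairing of heavy paths resembles the interested path pairs of~\cite{MN20}. The structural facts we need follow from a classical inequality for three cuts~\cite{Lov79}, and Bencz\'ur~\cite{Ben95} gave a much finer description of near-minimum cuts. Hubs are named after the labels used for distance queries~\cite{CHKZ03}. The Held--Karp bound has also been studied in the semi-streaming model~\cite{Ali26}.

\subsection{Paper Organization}
Section~\ref{sec:prelim} collects the tools that we cite. Section~\ref{sec:mwu} proves Theorem~\ref{thm:solver}, and Section~\ref{sec:cc} derives Theorem~\ref{thm:main} from it. Two auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model of Computation.}
We work in the work-depth model with concurrent reads and writes. Operations on real numbers, including floor, $\exp$ and $\ln$, have unit cost. We freely use the standard algorithms with nearly linear work and polylogarithmic depth for sorting, prefix sums, minimum spanning trees, range trees, and heavy path and centroid decompositions.

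\paragraph{Graphs and Cuts.}
The set of edges with exactly one endpoint in $S$ is $\delta(S)$. The shortest-path distance under $c$ is $\dist$. We write $\one_S$ and $\one_v$ for indicator vectors, $[P]$ for the indicator of a statement $P$, and $\clip_J$ for the projection onto an interval $J$, applied coordinatewise to vectors. The volume $\vol(S)$ is the sum of the degrees in $S$. A graph is a \emph{$\phi$-expander} if $|\delta(S)|\ge\phi\min\{\vol(S),\vol(V\setminus S)\}$ for all $S$.

\paragraph{Parallel Graph Algorithms.}
Each of the next three theorems concerns a graph with $n$ nodes and $m$ edges. The algorithms succeed with high probability and take $\tO(m+n)$ work and $\tO(1)$ depth.

\begin{theorem}[Tree Packing {\cite{Kar00}}; see {\cite[Section 2]{KWY24}}]\label{thm:trees}
Given nonnegative edge weights with a positive minimum cut, one can compute $O(\log n)$ spanning trees such that every cut of weight at most $1.2$ times the minimum contains at most two edges of one of the trees.
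\end{theorem}

\begin{theorem}[Distances]\label{thm:dist}
Let the graph be connected, with polynomially bounded positive integer costs.
\begin{enumerate}
\item[(a)] \cite{REGH22} One can compute $\chi:V\to\R^k$ with $k=\tO(1)$ such that, for all $u,v$,
\[\dist(u,v)\le\|\chi(u)-\chi(v)\|_1\le\tO(1)\cdot\dist(u,v).\]
\item[(b)] \cite{ASZ20,Li20} Given node demands that sum to zero, one can compute an uncapacitated flow that routes them and costs at most twice the optimum.
\end{enumerate}
\end{theorem}

\begin{theorem}[Expander Decomposition {\cite{CMPS25}}]\label{thm:exp}
For some $\phi=1/\log^{O(1)}n$, one can partition the nodes into sets that induce $\phi$-expanders, with at most $m/2$ edges between different sets.
\end{theorem}

\section{Parallel MWU with Friction}\label{sec:mwu}

In this section, we prove Theorem~\ref{thm:solver}. Let $L:=\lceil\ln N\rceil^{C}$ for a sufficiently large constant $C$, and set
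\[\kappa:=L^{-5},\qquad\theta:=L^{-10},\qquad\zeta:=L^{-13},\qquad\eta:=L^{-14},\qquad t_{\max}:=\lceil L/(\eta\eps)\rceil.\]
By adding isolated nodes, we may assume that $N$ is large. Then $L$ exceeds any fixed multiple of $\ln(ML)+\ln t_{\max}$. Constants in $O(\cdot)$ do not depend on $L$.

For an arc set $X$, let $V(X)$ be its set of endpoints. Degrees and volumes in $X$ ignore directions. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Sampled Expanders]\label{lem:sample}
In $\tO(N+|F|)$ work and $\tO(1)$ depth, an arc set $F$ can be partitioned into sets $X$, each with a vector $w\in\R^X_{\ge0}$, so that the following hold with high probability in $N$. Every node lies in $O(\log N)$ of the sets $V(X)$, and for every $X$:
\begin{enumerate}
\item[(a)] $w$ has $\tO(|V(X)|)$ nonzero entries and $w(X)\le2|X|$.
\item[(b)] For all $\pi\in\R^{V(X)}$, we have $\big|\sum_{e=(i,j)\in X}(w_e-1)\clip_{[-1,L]}(\pi_i-\pi_j)\big|\le\zeta|X|$.
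\item[(c)] For every pseudometric $\mu$ on $V(X)$,
\[\sum_{i,j\in V(X)}\frac{\deg(i)\deg(j)}{2|X|}\,\mu(i,j)\le\frac L2\sum_{e=(i,j)\in X}w_e\,\mu(i,j).\]
\end{enumerate}
\end{lemma}

We invoke the lemma polynomially many times with fresh randomness, and assume that it always succeeds. Since (b) and (c) hold for all $\pi$ and $\mu$, it does no harm that later iterates depend on $w$.

\subsection{The Algorithm}

We have $\val(y)=\max_{z\in[-1,1]^d}\mathcal L(y,z)$, where $\mathcal L(y,z):=h^\top z-y^\top(Az-b)$. Round $t$ chooses $y_t\ge0$ and $z_t\in[-1,1]^d$. The \emph{violations} and \emph{node potentials} at time $t$ are
\[u(t):=\eta\sum_{\tau\le t}(Az_\tau-b),\qquad\pi_t(i):=\eta\sum_{\tau\le t}\ang{a_i,z_\tau}.\]
For $e=(i,j)$, we have $u_e(t)=\pi_t(i)-\pi_t(j)-\eta tb_e$, and $u_e$ changes by at most $2\eta$ per round. We maintain $\pi_t$, but not $u(t)$.

\paragraph{Weights and Classes.}
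Define the potential, the \emph{scale} and the \emph{mass} of $u\in\R$ by
\[\psi(u):=\frac1M\begin{cases}\exp(u)&u\ge0\\ 1-\ln(1-u)&u<0,\end{cases}\qquad s(u):=\max\{1,1-u\},\qquad\omega(u):=\frac{\exp(\max\{u,0\})}M.\]
Then $\psi'=\omega/s$ and $\psi''=\omega/s^2$. The \emph{class} of $u$ is $q:=\lfloor\ln(M\psi'(u))\rfloor$. With $g_q:=\exp(q)/M$, $s_q:=\max\{1,\exp(-q)\}$ and $\omega_q:=g_qs_q$, we have
\begin{equation}\label{eq:class}
g_q\le\psi'(u),\qquad s(u)\le s_q\le3s(u),\qquad 1/M\le\omega_q\le\omega(u)\le3\omega_q.
\end{equation}
Every arc stores a number $\bar u_e$, and its class is the class of $\bar u_e$. To \emph{refresh} $e$ at time $t$ is to set $\bar u_e\gets u_e(t)$. All arcs are refreshed at time $0$.

\paragraph{Epochs and Groups.}
The first \emph{epoch} starts at time $0$. If an epoch starts at $t_0$, then the next one starts at $t_0+1+\lfloor\eta t_0\rfloor$. The quantity $t_0+1/\eta$ grows by a factor of at least $1+\eta/2$ per epoch, so there are at most $L/\eta$ epochs.

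A \emph{group} is a set $X$ of arcs with a vector $w^X$ from Lemma~\ref{lem:sample}. Neither of them ever changes. At the time $t_X$ when $X$ is created, its arcs have a common class $q$, and we put $(g_X,s_X,\omega_X):=(g_q,s_q,\omega_q)$. A group is \emph{open} until the algorithm closes it, at the latest when the next epoch starts. An arc is \emph{watched} by the most recently created group that contains it. We keep track of
\[\Omega:=\sum_{X\text{ created so far}}\omega_X|X|.\]
The \emph{displacements} of an arc $e\in X$ and of a node $i\in V(X)$ are
\[\Delta^X_e(t):=\frac{u_e(t)-u_e(t_X)}{s_X},\qquad\pi^X_t(i):=\frac{\pi_t(i)-(1+\gamma)\pi_{t_X}(i)}{s_X},\qquad\text{where }\gamma:=\frac{t-t_X}{t_X+1/\eta}.\]
The length of an epoch ensures that $\gamma\le\eta$ while $X$ is open. For $e=(i,j)$, substitution gives
\begin{equation}\label{eq:drift}
\Delta^X_e(t)-\big(\pi^X_t(i)-\pi^X_t(j)\big)=\gamma\,\frac{u_e(t_X)-b_e}{s_X}.
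\end{equation}

\paragraph{Friction.}
Every arc $e\in X$ with $w^X_e>0$ has a state, given by $p^X_e(t_X):=0$ and
\begin{equation}\label{eq:friction}
p^X_e(t):=\clip_{[-1,1]}\Big(p^X_e(t-1)+\frac{\eta(A_ez_t-b_e)}{\zeta s_X}\Big).
\end{equation}
An arc $e\in X$ is \emph{active} in $X$ until it is first refreshed at a time $t$ with $\Delta^X_e(t)\le-1$. The weights in round $t$ are
\begin{equation}\label{eq:y}
y_t(e):=\psi'(\bar u_e)+\kappa\sum_{\text{open }X\ni e}g_X\Big(w^X_e\big(1+p^X_e(t)\big)-[e\text{ is active in }X]\Big).
\end{equation}
The term $w^X_ep^X_e(t)$ is the friction. The extra $w^X_e$ keeps the weight nonnegative, and the indicator cancels it on average.

The right side of \eqref{eq:y} depends on $z_t$ through \eqref{eq:friction}. Let $y(z)$ denote its value for the choice $z_t=z$. Let $D$ be the diagonal matrix with entries
\[D_k:=\frac1d+2L^{-6}\sum_{X\text{ created so far}}g_X\sum_{e\in X}w^X_e|A_{ek}|.\]

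\paragraph{Main Loop.}
Set $\hat z_0:=0$ and perform Step 4 for time $0$. For $t=1,2,\dots$, do the following.
\begin{enumerate}
\item \textbf{Play.} Let $F(z):=\clip_{[-1,1]}\big(\hat z_{t-1}+D^{-1}(h-A^\top y(z))\big)$. Obtain $z_t$ by applying $F$ to the zero vector $L$ times. Set $y_t:=y(z_t)$ and $\hat z_t:=F(z_t)$.
\item \textbf{Refresh.} In every open group $X$, compute a degree-weighted median of $\pi^X_t$. \emph{Mark} in $X$ all the nodes whose displacement differs from it by more than $\theta$. Refresh the arcs that are watched by $X$ and have an endpoint newly marked in $X$. If an epoch starts at time $t$, refresh all arcs.
\item \textbf{Test.} If $t=t_{\max}$, or $\sum_e\omega(\bar u_e)>L$, or $\Omega>L^{19}$, return $\bar y:=\frac1t\sum_{\tau\le t}y_\tau$.
\item \textbf{Regroup.} If an epoch starts at time $t$, close all groups. Otherwise, let $t_0$ be the start of the current epoch and let $2^k$ be the largest power of two that divides $t-t_0$. Close the groups created after time $t-2^k$. The \emph{batch} at time $t$ consists of the arcs refreshed at time $t$ and the arcs watched by the groups just closed. Apply Lemma~\ref{lem:sample} to each class of the batch, and create a group from every part.
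\end{enumerate}

Step 4 is a binary counter. The open groups come from at most $\log_2t_{\max}+2\le L$ batches, so an arc belongs to at most $L$ open groups. Whenever an arc enters a new batch without being refreshed, the exponent $k$ of its batch increases. Hence, \emph{an arc enters at most $L$ batches from one refresh to the next}. A batch adds at most $\sum_e\omega(\bar u_e)\le L$ to $\Omega$, so $\Omega\le L^{19}+L$ throughout.

\subsection{Analysis}

We first check that the stored values are accurate.

\begin{lemma}\label{lem:inv}
In every round $t$, both before and after Step 2, the following hold.
\begin{enumerate}
\item[(a)] Every arc satisfies $|u_e(t)-\bar u_e|\le12L\theta\,s(\bar u_e)$ and $u_e(t)\le\ln(ML)+1$.
\item[(b)] For every open $X$ and $e=(i,j)\in X$, we have $|\Delta^X_e(t)-(\pi^X_t(i)-\pi^X_t(j))|\le\zeta$ and $\Delta^X_e(t)\le L$.
\item[(c)] $y_t\ge0$ and $\|y_t\|_1\le L^{20}$.
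\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $t$. By (a) at time $t_X$, we have $-2s_X\le u_e(t_X)\le\ln(ML)+1$. So the right side of \eqref{eq:drift} is at most $\eta L=\zeta$ in absolute value.

Suppose that $X$ watches $e$ when round $t$ begins. Then no endpoint of $e$ is marked in $X$, so $|\Delta^X_e(t-1)|\le2\theta+\zeta$ and $|\Delta^X_e(t)|\le4\theta$. Since its last refresh, $e$ has been watched by at most $L$ groups, all of the same class. This gives $|u_e(t)-\bar u_e|\le4L\theta s_X\le12L\theta\,s(\bar u_e)$. The algorithm did not stop at time $t-1$, so $\bar u_e\le\ln(ML)$ when round $t$ begins. Hence $u_e(t)\le\ln(ML)+1$, which also implies $\Delta^X_e(t)\le L$.

For (c), let $e$ be active in $X$, and let $u^\circ$ be its stored value when $X$ was created. Then $\bar u_e\ge u^\circ-2s_X$. If $u^\circ\ge0$, then $s_X=1$, and $\psi'(\bar u_e)\ge g_X/8$ because $\ln\psi'$ is $1$-Lipschitz. If $u^\circ<0$, then $s(\bar u_e)\le3s_X$, so $\psi'(\bar u_e)\ge1/(3Ms_X)=g_X/3$. The negative terms in \eqref{eq:y} thus total at most $8\kappa L\,\psi'(\bar u_e)\le\psi'(\bar u_e)$. Finally, $\|y_t\|_1\le L+4\kappa\Omega\le L^{20}$.
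\end{proof}

By (a), replacing $\bar u_e$ with any number between $\bar u_e$ and $u_e(t)$ changes its scale and its mass by a factor of at most $2$, and its class by at most $1$.

From now on, let $t$ be the last round, and let $\Omega$ have its final value. Define
\[\reg:=\max_{z\in[-1,1]^d}\sum_{\tau\le t}\ang{h-A^\top y_\tau,z-z_\tau},\qquad\gain:=\sum_{\tau\le t}\ang{y_\tau,u(\tau)-u(\tau-1)}.\]
Then $t\val(\bar y)=\reg+\sum_\tau\mathcal L(y_\tau,z_\tau)$. Also, $\mathcal L(y_\tau,z_\tau)\le\val(y^*)+\ang{y^*-y_\tau,Az_\tau-b}$. Therefore,
\begin{equation}\label{eq:master}
\eta t\big(\val(\bar y)-\val(y^*)\big)\le\eta\cdot\reg+\ang{y^*,u(t)}-\gain.
\end{equation}

\begin{lemma}[Regret]\label{lem:regret}
$\reg\le3+8L^{-6}\Omega$.
\end{lemma}

\begin{proof}
We have $\kappa\eta/\zeta=L^{-6}$, $s_X\ge1$ and $\|A_e\|_1\le1$. So \eqref{eq:friction} and \eqref{eq:y} give
\[\big|\big(A^\top(y(z)-y(z'))\big)_k\big|\le\tfrac12D_k\|z-z'\|_\infty.\]
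Thus $F$ is a $\frac12$-contraction in $\ell_\infty$, and $\|z_\tau-\hat z_\tau\|_\infty\le2^{-L}$. By Lemma~\ref{lem:inv}(c), replacing every $z_\tau$ with $\hat z_\tau$ changes $\reg$ by at most $t_{\max}(1+L^{20})2^{-L}\le1$.

Let $r:=h-A^\top y_\tau$. The point $\hat z_\tau$ is the projection of $\hat z_{\tau-1}+D^{-1}r$ onto the box. Hence, for every $z$ in the box and every coordinate $k$,
\[r_k(z-\hat z_\tau)_k\le D_k(\hat z_\tau-\hat z_{\tau-1})_k(z-\hat z_\tau)_k\le\tfrac12D_k\big((z-\hat z_{\tau-1})_k^2-(z-\hat z_\tau)_k^2\big).\]
Since $D_k$ never decreases, the sum over $\tau$ is at most twice the final value of $D_k$. By Lemma~\ref{lem:sample}(a), $\sum_kD_k\le1+4L^{-6}\Omega$.
\end{proof}

For $e\in X$, let $\lambda^X_e:=\min\{1,\max_\tau|\Delta^X_e(\tau)|\}$, where $\tau$ ranges over the lifetime of $X$. We call
\[\cD:=\sum_X\omega_X\sum_{e\in X}w^X_e\lambda^X_e\]
the \emph{dissipation}. The next two lemmas show that friction earns $\kappa\cD$, and that $\cD$ pays for all the groups.

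\begin{lemma}[Gain]\label{lem:gain}
$\gain\ge\sum_e\psi(u_e(t))-1+\kappa\cD-O(L^{-18})\,\Omega$.
\end{lemma}

\begin{proof}
We consider the terms of \eqref{eq:y} separately. Take the period from a refresh of $e$ to its next refresh, or to time $t$. Let $u$ be the violation at the end of this period. By Taylor's theorem, $\psi''=\omega/s^2$ and Lemma~\ref{lem:inv}(a), the term $\psi'(\bar u_e)$ earns
\[\psi'(\bar u_e)(u-\bar u_e)\ge\psi(u)-\psi(\bar u_e)-O(L^2\theta^2)\,\omega(\bar u_e).\]
At the start of the period, $e$ entered a group and added at least $\omega(\bar u_e)/3$ to $\Omega$. So these terms together earn at least $\sum_e\psi(u_e(t))-1-O(L^{-18})\Omega$.

Now fix a group $X$ and drop the superscript. Let $\Delta_e$ be the displacement at the end of its lifetime. Let $\Delta^\circ_e$ be the displacement when $e$ ceased to be active, or $\Delta_e$ if this never happened. The terms of $X$ earn exactly
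\[\kappa\omega_X\sum_{e\in X}\big(w_e(\Delta_e+f_e)-\Delta^\circ_e\big),\qquad\text{where }f_e:=\sum_\tau p_e(\tau)\big(\Delta_e(\tau)-\Delta_e(\tau-1)\big).\]
Write $\Delta_e(\tau)-\Delta_e(\tau-1)=\zeta(p_e(\tau)-p_e(\tau-1))+o_\tau$. By \eqref{eq:friction}, $o_\tau$ is nonzero only if $p_e(\tau)$ equals the sign of $o_\tau$. Moreover, $\sum_\tau p_e(\tau)(p_e(\tau)-p_e(\tau-1))\ge0$ because $p_e$ starts at $0$. It follows that
\[f_e\ge\sum_\tau|o_\tau|\ge\max_\tau|\Delta_e(\tau)|-\zeta.\]
Let $\tilde\Delta_e:=\max\{\Delta_e,-1\}$, so that $\Delta^\circ_e\le\tilde\Delta_e$. We claim that $\Delta_e+f_e\ge\tilde\Delta_e+\lambda_e-\zeta$. This is clear if $\Delta_e\ge-1$. Otherwise, the left side is at least $-\zeta$, and the right side equals $-\zeta$.

By Lemma~\ref{lem:inv}(b), $\tilde\Delta_e$ is within $\zeta$ of $\clip_{[-1,L]}(\pi_i-\pi_j)$, where $\pi$ is the final node displacement. So Lemma~\ref{lem:sample}(a) and (b) give $\sum_e(w_e-1)\tilde\Delta_e\ge-4\zeta|X|$. Hence, $X$ earns at least $\kappa\omega_X(\sum_ew_e\lambda_e-6\zeta|X|)$. We sum over $X$ and use $\kappa\zeta=L^{-18}$.
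\end{proof}

\begin{lemma}[Recourse]\label{lem:recourse}
$\Omega\le2L^{17}+6L^{12}\cD$.
\end{lemma}

\begin{proof}
Fix a group $X$, and let $Z_X$ be the set of nodes ever marked in it. Consider the pseudometric $\mu(i,j):=\min\{1,\max_\tau|\pi^X_\tau(i)-\pi^X_\tau(j)|\}$. If $i\in Z_X$, then by the choice of the median, the nodes $j$ with $\mu(i,j)\ge\theta$ have volume at least $|X|$. Lemma~\ref{lem:sample}(c) and Lemma~\ref{lem:inv}(b) now give
\begin{equation}\label{eq:marked}
\theta\vol(Z_X)\le L\sum_{e\in X}w^X_e(\lambda^X_e+\zeta).
\end{equation}

Give each refresh before time $t$ the charge $\omega_q$, where $q$ is the new class of the arc. An arc enters at most $L$ batches per refresh, so $\Omega$ is at most $L$ times the total charge. The refreshes at the start of one epoch have total charge at most $L$, by the test in Step 3. Over all epochs, this is at most $L^{16}$. Every other refresh is caused by a marked node of some group $X$, and has charge at most $3\omega_X$. By \eqref{eq:marked},
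\[\Omega\le L^{17}+\frac{3L^2}\theta(\cD+2\zeta\Omega)=L^{17}+3L^{12}\cD+\frac{6\Omega}L.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
We prove correctness and then bound the running time.

\paragraph{Correctness.}
Lemma~\ref{lem:inv}(a) gives $\ang{y^*,u(t)}\le\ln(ML)+1$. Since $|u_e(t)|\le t_{\max}$, it also gives
\[\sum_e\psi(u_e(t))\ge\sum_e\omega(u_e(t))-\ln(1+t_{\max})\ge\frac12\sum_e\omega(\bar u_e)-\ln(1+t_{\max}).\]
By Lemma~\ref{lem:recourse}, $\kappa\cD\ge L^{-17}\Omega/6-1/3$. This dominates the terms $O(L^{-18})\Omega$ and $8\eta L^{-6}\Omega$ that come from Lemmas~\ref{lem:gain} and~\ref{lem:regret}. Substituting into \eqref{eq:master}, we obtain
\[\eta t\big(\val(\bar y)-\val(y^*)\big)\le\frac L2-\frac12\sum_e\omega(\bar u_e)-L^{-18}\Omega.\]
If $t=t_{\max}$, then $\val(\bar y)-\val(y^*)\le\eps$. Under either of the other stopping conditions, the right side is negative.

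\paragraph{Running Time.}
Since $\omega_X\ge1/M$, all the groups together have at most $M\Omega=\tO(M)$ arcs. This also bounds the number of refreshes, up to $M$ more in the last round. A batch has at most $L$ classes, so creating groups takes $\tO(M+Nt_{\max})$ work in total. A refresh evaluates $u_e(t)$ from $\pi_t$ and visits the at most $L$ open groups that contain $e$. A node scans its arcs in $X$ only when it is first marked in $X$. These operations take $\tO(M)$ work in total.

At any time, the open groups have $\tO(N)$ nodes and $\tO(N)$ arcs with $w^X_e>0$, counted with multiplicity. So we can recompute all node displacements, medians and friction states in every round. The part of \eqref{eq:y} that does not involve friction changes at $e$ only when $e$ is refreshed, or when a group containing $e$ is created or closed. We maintain its product with $A^\top$, as well as $D$ and $\sum_e\omega(\bar u_e)$, at a cost of $\tO(1)$ per change. We accumulate its contribution to $\bar y$ using time stamps. An evaluation of $F$ then takes $\tO(N)$ work.

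All the changes in a round are processed together by sorting and prefix sums. Hence, each of the $\tO(1/\eps)$ rounds has depth $\tO(1)$, and the total work is $\tO(M+N/\eps)$.
\end{proof}

\section{Approximating the Cut Covering LP}\label{sec:cc}

\paragraph{Preprocessing.}
Let $\mst$ be the cost of a minimum spanning tree. It is well known that $\mst/2\le\OPT\le\mst$. Among parallel edges, we keep only a cheapest one. We delete the edges of cost greater than $\mst$, since such an edge can be replaced by the whole tree. We then round all costs up to multiples of $\eps\cdot\mst/m$. An optimal solution has entries at most $1$, so this increases $\OPT$ by a factor of at most $1+2\eps$.

After scaling, the costs are positive integers of size $O(m/\eps)$. If $1/\eps$ exceeds a sufficiently large fixed power of $n$, a sequential polynomial-time algorithm solves \eqref{lp:cc} exactly in $\tO(1/\eps)$ time. We may therefore assume that $1/\eps$ and the costs are polynomially bounded in $n$. From now on, $\OPT$ and $\mst$ refer to the rounded costs.

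\paragraph{Phase Algorithm.}
Fix a root $\rho\in V$. The algorithm proceeds in phases, each of which starts with a feasible solution $x$. We write $\cut(S):=x(\delta(S))$ and
\[\cF:=\{\emptyset\ne S\subseteq V\setminus\{\rho\}:\cut(S)<1.1\},\qquad\cF^+:=\{\emptyset\ne S\subseteq V\setminus\{\rho\}:\cut(S)<1.2\}.\]

\begin{theorem}[Phase Algorithm]\label{thm:phase}
Given a feasible $x$, one can compute with high probability a vector $x^+\ge0$ such that $c^\top x^+\le(1+\eps)\OPT$ and $x^+(\delta(S))\ge1$ for all $S\in\cF$. This takes $\tO(m+n/\eps)$ work and $\tO(1/\eps)$ depth.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the indicator vector of a minimum spanning tree. In every phase, replace $x$ with $(10x+x^+)/11$. A set in $\cF$ is covered by both $x$ and $x^+$. Any other nonempty set avoiding $\rho$ is covered by $10x/11$ alone. So $x$ remains feasible. The excess of its cost over $(1+\eps)\OPT$ is initially at most $\OPT$, and shrinks by a factor of $10/11$ per phase. After $O(\log(1/\eps))$ phases, the cost is $(1+O(\eps))\OPT$. It remains to rescale $\eps$ by a constant.
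\end{proof}

The rest of the section proves Theorem~\ref{thm:phase}.

\subsection{Near-Minimum Cuts}

For $u,v\in V$, let $I(u,v)$ be the intersection of all the members of $\cF$ that contain $u$ and $v$. If there are none, let $I(u,v):=V$. Note that $a,b\in I(u,v)$ implies $I(a,b)\subseteq I(u,v)$. In a family of sets, a node is \emph{private} to a set if it lies in no other set of the family.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item[(a)] If $S_1,S_2,S_3\subseteq V$ have a common node and $\cut(S_i)<1.2$ for each $i$, then one of them has no private node.
\item[(b)] Either $I(u,v)=V$ or $I(u,v)\in\cF^+$.
\item[(c)] For all $r,a_1,a_2,a_3\in V$, there are $i\ne j$ such that $a_i\in I(r,a_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Label each node by its membership pattern in $\{0,1\}^3$. If the claim fails, then the patterns $111,100,010,001$ define four disjoint nonempty sets. Their cuts have total weight at least $4$. An edge is counted in $\sum_i\cut(S_i)$ as many times as the Hamming distance between its two labels. It is counted no more often in the four cuts, because any two of the four patterns are at distance $2$. Hence $4\le\sum_i\cut(S_i)<3.6$, a contradiction.

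(b) If $I(u,v)\ne V$, write it as the intersection of a minimal subfamily of $\cF$. The complements of these sets all contain $\rho$, and each has a private node. By (a), there are at most two sets, say $S$ and $S'$, possibly equal. By submodularity, $\cut(S\cap S')\le\cut(S)+\cut(S')-\cut(S\cup S')<1.2$.

(c) Otherwise, $a_j$ is private to $I(r,a_j)$ for each $j$. By (b), these three sets belong to $\cF^+$. They all contain $r$, contradicting (a).
\end{proof}

To test membership in $I(u,v)$, we use a data structure from Appendix~\ref{app}.

\begin{lemma}[Rectangle Minima]\label{lem:rect}
Let an $n\times n$ matrix $W$ be given as a weighted sum of $k$ indicator matrices of rectangles. After $\tO(n+k)$ work and $\tO(1)$ depth, the minimum of $W$ over any rectangle can be found in $\tO(1)$ time.
\end{lemma}

Apply Theorem~\ref{thm:trees} to $x$, and root each tree $T$ at $\rho$. For $a\ne\rho$, let $T_a$ be the set of descendants of $a$, including $a$. By convention, $T_\rho:=\emptyset$. Every $S\in\cF^+$ equals the symmetric difference $T_a\triangle T_b$ for some tree $T$ and nodes $a,b$. Decompose the forest $T-\rho$ into heavy paths, and number the nodes in a preorder that visits heavy children first. Then every heavy path is an interval. Let $W_T(a,b):=\cut(T_a\triangle T_b)$.

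\begin{lemma}[Cut Oracle]\label{lem:oracle}
After $\tO(m)$ work and $\tO(1)$ depth, one can find the minimum of any $W_T$ over a rectangle, and decide whether $r\in I(u,v)$, in $\tO(1)$ time per query.
\end{lemma}

\begin{proof}
For a node $v$, the set $\{a:v\in T_a\}$ is a union of $O(\log n)$ intervals. Hence, for an edge $e$, so is $P_e:=\{a:e\in\delta(T_a)\}$. The edge lies in $\delta(T_a\triangle T_b)$ if and only if exactly one of $a,b$ belongs to $P_e$. So $W_T$ is a weighted sum of $O(m\log^2n)$ rectangles, and Lemma~\ref{lem:rect} applies.

Likewise, the pairs $(a,b)$ for which $T_a\triangle T_b$ contains $u$ and $v$ but not $r$ form $O(\log^2n)$ rectangles. We have $r\notin I(u,v)$ if and only if, for some $T$, one of these rectangles has an entry below $1.1$.
\end{proof}

\subsection{Covering the Near-Minimum Cuts by Clusters}

A \emph{cluster} is a set $C\subseteq V\setminus\{\rho\}$ with a designated \emph{center} $r_C\in C$.

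\begin{lemma}\label{lem:clusters}
In $\tO(m)$ work and $\tO(1)$ depth, one can compute a family of clusters such that every node lies in at most $\beta=O(\log^3n)$ of them, and every $S\in\cF^+$ satisfies $r_C\in S\subseteq C$ for some cluster $C$.
\end{lemma}

\begin{proof}
We create two kinds of clusters for each tree $T$. First, we take the pieces of a centroid decomposition of $T-\rho$, centered at their centroids. A node lies in $O(\log n)$ pieces. If $S$ is connected in $T$, then the smallest piece containing $S$ has its centroid in $S$. This handles all sets $T_a\triangle T_b$, except for unions $T_a\cup T_b$ in which $a$ and $b$ are \emph{unrelated}, meaning that neither is an ancestor of the other.

For a heavy path $P$, let $V_P$ be the set of descendants of its top node. Call $P$ a \emph{partner} of a heavy path $Q$ if $V_P$ comes entirely after $V_Q$ in the preorder, and $W_T(a,b)<1.2$ for some $a\in P$ and $b\in Q$. The cluster of $P$ is
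\[V_P\ \cup\bigcup_{Q:\ P\text{ is a partner of }Q}V_Q,\]
and its center is the bottom node of $P$. Suppose that $S=T_a\cup T_b\in\cF^+$ with unrelated $a\in P$ and $b\in Q$. By symmetry, we may assume that $V_Q\subseteq V_P$ or that $V_P$ comes after $V_Q$. In both cases, $S$ lies in the cluster of $P$ and contains its center.

We claim that $Q$ has $O(\log n)$ partners. Choose a witness $(a_P,b_P)$ for each partner $P$. All the sets $T_{a_P}\cup T_{b_P}$ contain the bottom node of $Q$, and no $a_P$ lies in $V_Q$. If three of the nodes $a_P$ were pairwise unrelated, they would be private to their sets, contradicting Lemma~\ref{lem:structure}(a). So the nodes $a_P$ lie on two root-to-leaf paths, which meet $O(\log n)$ heavy paths. A node belongs to $O(\log n)$ sets $V_Q$, and hence to $O(\log^2n)$ clusters per tree.

To list the partners of $Q$, find the first $a$ after $V_Q$ with $\min_{b\in Q}W_T(a,b)<1.2$ by binary search with Lemma~\ref{lem:oracle}. Record its heavy path, skip to the end of that path, and repeat. We do this for all $Q$ in parallel.
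\end{proof}

\subsection{Choosing Hubs}

Hubs must be close to their edges in the metric. We measure closeness by a random hierarchy, using the standard shifted grids of Indyk and Thaper~\cite{IT03}.

Let $H:=\lceil\log_2(n\max_ec_e)\rceil$, and let $\chi:V\to\R^k$ be given by Theorem~\ref{thm:dist}(a). Choose a uniformly random shift in $[0,2^H/k)^k$. For $0\le i<H$, let $\cK_i$ be the partition of $V$ induced by the shifted grid with side length $2^i/k$. Let $\cK_H:=\{V\}$. These partitions are nested, $\cK_0$ consists of singletons, and any two nodes in a part of $\cK_i$ are at distance at most $2^i$.

The \emph{level} $\ell(e)$ of an edge $e$ is the least $i$ such that $2^i\ge c_e$ and both endpoints lie in one part of $\cK_i$. We denote this part by $K_e$. The partition $\cK_i$ separates the endpoints with probability $\tO(c_e/2^i)$. Summing over the levels gives
\begin{equation}\label{eq:stretch}
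\mathbb E\big[2^{\ell(e)}\big]=\tO(c_e).
\end{equation}

\begin{lemma}[Hubs]\label{lem:hubs}
In $\tO(m)$ work and $\tO(1)$ depth, one can assign to every edge $e=\{u,v\}$ a hub $r(e)\in K_e\cap I(u,v)$ such that the edges at any one node have $\tO(1)$ distinct hubs.
\end{lemma}

\begin{proof}
For every cluster $C$ and every part $K$ that meets it, we compute a set $Z(C,K)\subseteq C\cap K$ of at most two nodes, which meets $I(r_C,u)$ for all $u\in C\cap K$. To do so, split $C\cap K$ into halves, recurse, and take the union of the two answers. While three or more nodes remain, find distinct $a,a'$ among them with $a\in I(r_C,a')$, and discard $a'$. Such a pair exists by Lemma~\ref{lem:structure}(c). Discarding $a'$ is safe, because $a'\in I(r_C,u)$ implies $a\in I(r_C,u)$. The sets $C\cap K$ have total size $\tO(n)$.

Fix one node in every part. The \emph{candidates} for $e=\{u,v\}$ are the fixed node of $K_e$ and the members of $Z(C,K_e)$ for the clusters $C\supseteq\{u,v\}$. The edges at $u$ have at most $(H+1)(2\beta+1)$ candidates altogether. If $I(u,v)=V$, then every candidate lies in $I(u,v)$. Otherwise, Lemmas~\ref{lem:structure}(b) and~\ref{lem:clusters} give a cluster with $r_C\in I(u,v)\subseteq C$. Then $Z(C,K_e)$ meets $I(r_C,u)\subseteq I(u,v)$. We find a suitable candidate using Lemma~\ref{lem:oracle}.
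\end{proof}

\subsection{The Hub Program}

For each edge $e=\{u,v\}$, we introduce two variables $y_{uv},y_{vu}\ge0$. With $r=r(e)$, define
\[\Phi_{uv}(S):=\one_S(v)-\one_S(u)+2[u\in S,\ r\notin S]=\one_S(u)+\one_S(v)-2\cdot\one_S(u)\one_S(r).\]
If $S\in\cF$ contains $u$ and $v$, then it contains $r$. Checking the other three cases, we get
\begin{equation}\label{eq:sound}
\Phi_{uv}(S)\le[e\in\delta(S)]\qquad\text{for all }S\in\cF.
\end{equation}
The next lemma shows that nothing is lost by using $\Phi$ in place of cuts. Its proof is an uncrossing argument of the kind used in Frank's orientation theorems~\cite{Fra80}.

\begin{lemma}[Orientation]\label{lem:orient}
For every feasible solution $x^*$ to \eqref{lp:cc}, there is $y\ge0$ with $y_{uv}+y_{vu}=x^*_{\{u,v\}}$ on every edge, such that
\[\sum_{(u,v)}y_{uv}\Phi_{uv}(S)\ge[S\ne\emptyset,\ \rho\notin S]\qquad\text{for all }S\subseteq V.\]
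\end{lemma}

\begin{proof}
Let $\sigma(y,S)$ be the left side minus the right side, where $y$ ranges over the nonnegative splittings of $x^*$. By the minimax theorem, it suffices to show that $\max_y\mathbb E_{S\sim\nu}[\sigma(y,S)]\ge0$ for every distribution $\nu$ on subsets of $V$. Among the distributions that minimize this quantity, choose one that maximizes $\mathbb E|S|^2$.

The function $\Phi_{uv}$ is submodular. On nonempty sets, the right side equals the modular function $1-\one_S(\rho)$. Suppose that two sets in the support intersect and are not nested. Moving equal probability from them to their intersection and union does not increase $\mathbb E[\sigma(y,S)]$ for any $y$, and it increases $\mathbb E|S|^2$. So the support is laminar.

Consider an edge $e$ with hub $r$. The sets of the support that contain $r$ form a chain. We can therefore name the endpoints $u,v$ so that every set of the support containing $r$ and $u$ also contains $v$. Then $\Phi_{uv}(S)\ge[e\in\delta(S)]$ on the support, and we set $y_{uv}:=x^*_e$ and $y_{vu}:=0$. For this $y$, we have $\sum y_{uv}\Phi_{uv}(S)\ge x^*(\delta(S))$, and hence $\sigma(y,S)\ge0$, on the support.
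\end{proof}

The \emph{port} of the ordered pair $(u,v)$ is the triple $(u,r(e),\ell(e))$. By Lemma~\ref{lem:hubs}, there are $\tO(n)$ ports. For a port $p=(u,r,i)$, let $\ell(p):=i$, and let $Y_p$ be the sum of the variables $y_{uv}$ with this port. We view $p$ as an arc from $u$ to $r$ with capacity $2Y_p$.

For every cluster $C$ and every port $p$ with $u\in C$ or $r\in C$, we introduce a flow variable $f_{C,p}\ge0$ and a slack variable $f'_{C,p}\ge0$. There are $\tO(n)$ such pairs $(C,p)$. Define the residuals
\begin{align*}
\res_C&:=\Big(\one_{r_C}-\sum_{(u,v)}y_{uv}(\one_v-\one_u)-\sum_{p=(u,r,i)}f_{C,p}(\one_u-\one_r)\Big)\Big|_C\ \in\R^C,\\
\res_{C,p}&:=f_{C,p}+f'_{C,p}-2Y_p.
\end{align*}
We write $\res_C(K)$ for the sum of the entries of $\res_C$ in $K$. The \emph{hub program} asks to minimize
\begin{equation}\label{eq:hub}
\sum_{e=\{u,v\}}c_e(y_{uv}+y_{vu})+\sum_C\sum_{j<H}\ \sum_{K\in\cK_j,\,K\subseteq C}2^{j+2}|\res_C(K)|+\sum_{(C,p)}2^{\ell(p)}|\res_{C,p}|.
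\end{equation}

\begin{lemma}\label{lem:complete}
For every feasible solution $x^*$ to \eqref{lp:cc}, the hub program has a solution with $y_{uv}+y_{vu}=x^*_{\{u,v\}}$ in which all residuals vanish.
\end{lemma}

\begin{proof}
Take $y$ from Lemma~\ref{lem:orient}, and fix $C$. We look for a flow on all the ports, within their capacities, whose net outflow vector is $\one_{r_C}-\one_\rho-\sum y_{uv}(\one_v-\one_u)$. By the max-flow min-cut theorem, it exists if and only if $\one_S(r_C)-\one_S(\rho)\le\sum y_{uv}\Phi_{uv}(S)$ for all $S\subseteq V$. Lemma~\ref{lem:orient} guarantees this. Let $f_{C,p}$ be the flow on the ports that meet $C$, and let $f'_{C,p}$ be the unused capacity. As $\rho\notin C$, the residuals vanish.
\end{proof}

\begin{lemma}[Repair]\label{lem:repair}
Given any nonnegative solution to the hub program, one can compute $x^+\ge0$ such that $x^+(\delta(S))\ge1$ for all $S\in\cF$, and $c^\top x^+$ is at most the value of \eqref{eq:hub}. This takes $\tO(m)$ work and $\tO(1)$ depth.
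\end{lemma}

\begin{proof}
The vector $x^+$ is a sum of three parts, one for each term of \eqref{eq:hub}. The first part puts $y_{uv}+y_{vu}$ on each edge $\{u,v\}$.

For the second part, we route the demands $\res_C$ in the graph $G_C$ obtained by contracting $V\setminus C$, where the contracted node absorbs the imbalance. To bound the optimal cost, choose a representative in every part of the hierarchy, outside $C$ whenever possible. For each $K\in\cK_j$ with $K\subseteq C$, send $\res_C(K)$ from the representative of $K$ to that of its parent. This routes $\res_C$ at cost at most $\sum2^{j+1}|\res_C(K)|$. The graphs $G_C$ have $\tO(m)$ edges in total. We glue them at their contracted nodes and apply Theorem~\ref{thm:dist}(b) once. Every edge of $G$ receives the absolute flow values on all of its copies. The cost is at most the second term of \eqref{eq:hub}.

For the third part, choose for every port $p=(u,r,i)$ an edge $e_p=\{u,v\}$ such that $(u,v)$ has port $p$. Add $\sum_C|\res_{C,p}|$ to $e_p$. Since $c_{e_p}\le2^{\ell(p)}$, the cost is at most the third term.

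Now let $S\in\cF$, and choose $C$ with $r_C\in S\subseteq C$. Let $\mathcal P$ be the set of ports $(u,r,i)$ with $u\in S$ and $r\notin S$. Summing the definition of $\res_C$ over $S$ gives
\begin{align*}
1&\le\res_C(S)+\sum_{(u,v)}y_{uv}\big(\one_S(v)-\one_S(u)\big)+\sum_{p\in\mathcal P}f_{C,p}\\
&\le\sum_{(u,v)}y_{uv}\Phi_{uv}(S)+\res_C(S)+\sum_{p\in\mathcal P}|\res_{C,p}|.
\end{align*}
By \eqref{eq:sound}, the first part of $x^+$ puts at least the first sum on $\delta(S)$. The second part puts at least $\res_C(S)$ on $\delta(S)$. For $p\in\mathcal P$, the other endpoint $v$ of $e_p$ is outside $S$, because $r\in I(u,v)$. So $e_p\in\delta(S)$, and the third part contributes at least the last sum.
\end{proof}

\subsection{The Phase Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
We compute the cut oracle, the clusters, a random hierarchy and the hubs. We then write the hub program as a difference program.

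\paragraph{Scaling.}
The expressions $2^{j+2}\res_C(K)$ and $2^{\ell(p)}\res_{C,p}$ in \eqref{eq:hub} are $\tO(n)$ affine functions of the variables. The \emph{column} of a variable is its vector of coefficients in these functions. The level of a variable is that of its edge or port.

Consider a variable of level $i$. The two endpoints of its edge or port lie in one part of $\cK_i$, so its coefficient in $\res_C(K)$ vanishes for all $K\in\cK_j$ with $j\ge i$. Every node lies in at most $\beta$ clusters. Hence, its column has $\ell_1$-norm at most
\[2\beta\sum_{j<i}2^{j+2}+4\beta2^i\le\Lambda2^i,\qquad\text{where }\Lambda:=12\beta.\]
Its cost is at most $2^i$. For a parameter $\Gamma$, multiply each variable of level $i$ by $\Lambda2^i/\Gamma$, and divide the objective by $\Gamma$. The objective now has the form $\val(\cdot)$. The rows of $A$ are, up to a common sign, the columns divided by $\Lambda2^i$. In particular, $\|A_e\|_1\le1$ and $|b_e|\le1$.

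Fix an optimal solution $x^*$ to \eqref{lp:cc}, independently of the hierarchy. Let $y^*$ be the scaled solution from Lemma~\ref{lem:complete}. Then $\val(y^*)=\OPT/\Gamma$ and $h=A^\top y^*$. A port meets at most $2\beta$ clusters, so
\[\|y^*\|_1\le\frac{\Lambda(1+4\beta)}\Gamma\sum_e2^{\ell(e)}x^*_e.\]
Let $\Gamma$ be $\mst$ times a sufficiently large polylogarithmic factor. By \eqref{eq:stretch} and Markov's inequality, $\|y^*\|_1\le1$ with probability at least $1/2$. In this event, $\|h\|_1\le1$ as well.

\paragraph{The Digraph.}
Let $y_{uv}$ have level $i$ and port $p$. Its column is a difference of two vectors with $\tO(1)$ nonzero entries. The first comes from the term $\one_v$ and depends only on $v$. The second comes from the terms $\one_u$ and $Y_p$, and depends only on $p$. The scaling factor depends only on $i$. We therefore create a node for every pair $(v,i)$ and for every port, and represent $y_{uv}$ by an arc between $(v,i)$ and $p$.

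Each flow or slack variable gets a node of its own, which is joined to one common node with the zero vector. The resulting digraph is simple. It has $n\le N\le\tO(n)$ nodes and $M=2m+\tO(n)$ arcs.

\paragraph{Solving and Repairing.}
If $\|h\|_1>1$, we abandon the trial. Otherwise, we apply Theorem~\ref{thm:solver} with accuracy $\eps\cdot\mst/(2\Gamma)$, undo the scaling, and apply Lemma~\ref{lem:repair}. The resulting vector covers $\cF$. If $\|y^*\|_1\le1$, then its cost is at most $\OPT+\eps\cdot\mst/2\le(1+\eps)\OPT$. We run $O(\log n)$ trials with independent hierarchies and return the cheapest vector. Each trial takes $\tO(m+n/\eps)$ work and $\tO(1/\eps)$ depth.
\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Apply Theorem~\ref{thm:exp} to $F$ on all $N$ nodes, ignoring directions. Remove the arcs inside the parts and repeat. After $O(\log N)$ repetitions, $F$ is partitioned into $\phi$-expanders $X$, and every node lies in $O(\log N)$ of them.

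Fix $X$, and let $n_X:=|V(X)|$ and $R:=L^{30}$. Independently for each $e=(i,j)\in X$, set $w_e:=1/q_e$ with probability
\[q_e:=\min\Big\{1,\ R\Big(\frac1{\deg(i)}+\frac1{\deg(j)}+\frac{n_X}{|X|}\Big)\Big\},\]
and set $w_e:=0$ otherwise. The expected support size is at most $2Rn_X$. By a Chernoff bound, the support size is $O(Rn_X)$ with high probability.

Fix any $\xi\in[-L,L]^X$. The terms of $\sum_e(w_e-1)\xi_e$ are independent, have mean zero, and are bounded by $L|X|/(Rn_X)$ in absolute value. Their total variance is at most $L^2|X|^2/(Rn_X)$. By Bernstein's inequality,
\begin{equation}\label{eq:bernstein}
\Pr\Big[\Big|\sum_e(w_e-1)\xi_e\Big|>\frac{\zeta|X|}2\Big]\le2\exp\big(-c_0\zeta^2Rn_X/L^2\big)=2\exp(-c_0L^2n_X)
\end{equation}
for an absolute constant $c_0>0$. Taking $\xi$ to be the all-ones vector proves (a).

For (b), shrink to $L$ every gap longer than $L$ between consecutive values of $\pi$. This changes no clipped difference. After a shift, we may thus assume that $\pi\in[0,LN]^{V(X)}$. Round its entries down to multiples of $\zeta/6$. By (a), the sum in (b) changes by at most $\zeta|X|/2$. There are at most $\exp(Ln_X)$ rounded vectors, so (b) follows from \eqref{eq:bernstein} and a union bound.

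For (c), Cheeger's inequality shows that the effective resistance of $(i,j)$ in $X$ is at most $2\phi^{-2}(1/\deg(i)+1/\deg(j))$. Sampling each edge with probability at least the minimum of $1$ and a large multiple of $\log N$ times its effective resistance, and reweighting, preserves all cuts within a factor of $2$ with high probability~\cite{SS11,Tro12}. Hence,
\[w(\delta(S))\ge\frac\phi2\min\{\vol(S),\vol(V(X)\setminus S)\}\qquad\text{for all }S\subseteq V(X).\]
Place a demand of $\deg(i)\deg(j)/(2|X|)$ between every two nodes. The demand across any cut is then $O(1/\phi)$ times its capacity under $w$. The flow-cut gap for product demands is $O(\log N)$~\cite{LR99}, so the demands can be routed with congestion $O(\log N/\phi)$. Summing the triangle inequality along the flow paths proves (c), since $L$ is sufficiently large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rect}]
Pad $n$ to a power of two. By inclusion-exclusion, $W(a,b)$ is the total signed weight of those points $(p,q)$ with $p\le a$ and $q\le b$, in a set of at most $4k$ \emph{corners}. A range tree evaluates any entry in $\tO(1)$ time. Every query rectangle is a union of $O(\log^2n)$ products $I\times J$ of dyadic intervals, so it suffices to handle these. Let $a_0$ and $b_0$ be the first elements of $I$ and $J$.

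The function $b\mapsto\min_{a\in I}W(a,b)-W(a_0,b)$ is initially zero. It changes only at the second coordinates of corners whose first coordinate is in $I$. We tabulate it at these breakpoints, in order of increasing $|I|$. There are $O(k\log n)$ values in total. Each is obtained from the tables of the two halves of $I$ by binary search and a constant number of evaluations of $W$. This lets us find the minimum of any dyadic segment of a column in $\tO(1)$ time. We treat rows in the same way.

If $I\times J$ contains no corner, then $W(a,b)=W(a,b_0)+W(a_0,b)-W(a_0,b_0)$ on it. So its minimum is given by one column segment and one row segment. Only $O(k\log^2n)$ dyadic rectangles contain a corner. We tabulate their minima in order of increasing area. A single entry is evaluated directly. A larger rectangle is split into two halves, each of which is either already tabulated or free of corners. There are $O(\log n)$ stages, and the entries within a stage are computed in parallel.
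\end{proof}

\end{document}
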